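# The NLS with point nonlinearities in dimensions two and three: well-posedness and derivation from local equations and grids

Claude

*Autonomous unpublished manuscript*

**Abstract.** We derive the Schrödinger equation with nonlinearities concentrated at finitely many points of $\mathbb R^2$ or $\mathbb R^3$ from ordinary local NLS equations. In the plane we also derive it from the NLS on shrinking metric grids. Convergence holds in energy, for all finite-energy data, on every compact part of the lifespan. We prove well-posedness of the limit equation in the full energy space with any number of centres, and existence of strong solutions. Both were open in dimension two. Finally, we determine the singular limit of grid ground states with finitely many nonlinear vertices, answering a question of Barbera, Boni, Dovetta and Tentarelli.

## 1. Introduction

### 1.1 The point model

Let $d\in\{2,3\}$ and let $y_1,\dots,y_N\in\mathbb R^d$ be distinct. Inner products are antilinear in the first slot. For $\zeta\notin(-\infty,0]$, the Green function of $-\Delta+\zeta$ is $G_\zeta=\frac1{2\pi}K_0(\sqrt\zeta|x|)$ if $d=2$, and $G_\zeta=e^{-\sqrt\zeta|x|}/(4\pi|x|)$ if $d=3$. As $x\to0$ we have $G_\zeta=G_0-\theta(\zeta)+o(1)$, where, with $\gamma$ Euler's constant,
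$$G_0=-\frac{\log|x|}{2\pi},\quad \theta=\frac{\log(\sqrt\zeta/2)+\gamma}{2\pi}\quad(d=2),\qquad G_0=\frac1{4\pi|x|},\quad\theta=\frac{\sqrt\zeta}{4\pi}\quad(d=3).$$
Let $\Gamma(\zeta)$ be the matrix with diagonal entries $\theta(\zeta)$ and off-diagonal entries $-G_\zeta(y_j-y_k)$.

The *energy space* $X$ consists of the functions
$$u=\phi+\sum_jq_jG_\lambda(\cdot-y_j),\qquad \phi\in H^1(\mathbb R^d),\quad Qu:=q\in\mathbb C^N.$$
The $q_j$ are the *charges*. Define a quadratic form $\mathfrak h$ by
$$\mathfrak h[u]+\lambda\|u\|_2^2=\|\nabla\phi\|_2^2+\lambda\|\phi\|_2^2+\langle q,\Gamma(\lambda)q\rangle. \tag{1}$$
It is classical that $X,Q,\mathfrak h$ do not depend on $\lambda>0$, and that $\mathfrak h$ is the closed form of a point-interaction Hamiltonian $H$ [4, 8]. We fix a large $\lambda$, with $\Gamma(\lambda)\ge1$, and let $\|u\|_X^2$ be the quantity (1). Then $X\subset L^r$ for $2\le r<p_*$, where $p_*=\infty$ if $d=2$ and $p_*=3$ if $d=3$.

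Call $f:\mathbb C\to\mathbb C$ *admissible* if it is locally Lipschitz, real on $\mathbb R$, and satisfies $f(e^{i\alpha}z)=e^{i\alpha}f(z)$. For admissible $f_1,\dots,f_N$, $\kappa\in\mathbb R$ and $2<p<p_*$, the point NLS is the equation in $X^*$
$$i\partial_tu=Hu+Q^*f(Qu)+\kappa|u|^{p-2}u,\qquad f(q)=(f_j(q_j))_j. \tag{P}$$
For $\kappa=0$ it is the weak form of the free equation with the boundary conditions $u=q_jG_0(x-y_j)+f_j(q_j)+o(1)$ at $y_j$. Its energy is
$$E(u)=\mathfrak h[u]+\sum_jF_j(q_j)+\frac{2\kappa}p\|u\|_p^p,\qquad F_j(z)=2\int_0^{|z|}f_j.$$
A *weak solution* is a solution in $L^\infty_tX\cap W^{1,\infty}_tX^*$.

### 1.2 Previous results

The standard case is $f_j(z)=\beta|z|^{2\sigma}z$ and $\kappa=0$. It is surveyed in [19].

*Well-posedness* in the energy space is due to Adami and Teta [3] for the one-dimensional analogue, and to Adami, Dell'Antonio, Figari and Teta [1] for $d=3$. For $d=2$, Carlone, Correggi and Tentarelli [8] treat one centre, $\sigma\ge\frac12$, and a proper subspace of $X$. The survey [19, §3] describes the planar problem with several centres as "open (and far from being understood)", and lists planar strong solutions as missing. For one linear centre and $\kappa\ne0$, see [14].

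*Derivations* are due to Cacciapuoti, Finco, Noja and Teta. In dimension one they start from a local NLS [6]. In dimension three they name two natural approximations, a local one and a nonlocal rank-one one, and treat the second [7]. They obtain $L^2$ convergence with a rate, for operator-domain data and for $\beta\ge0$ or $\sigma<1$. To my knowledge, there was no derivation from a local equation for $d=3$, and none of any kind for $d=2$.

*On grids*, Dovetta [13] proved that NLS ground states converge to Euclidean ones. Barbera, Boni, Dovetta and Tentarelli [5] added periodic sets of nonlinear vertices. They left open whether finitely many nonlinear vertices produce a point nonlinearity in the plane.

### 1.3 New results

**Theorem 1.** *For every $u_0\in X$, equation (P) has a maximal solution $u\in C([0,T^*);X)$, unique among weak solutions. It conserves mass and energy and depends continuously on $u_0$. If $T^*<\infty$, then $\|u(t)\|_X\to\infty$ as $t\to T^*$. If the right side of (P) at $u_0$ belongs to $L^2$, then $u$ is a strong solution: $u\in C^1([0,T^*);L^2)$.*

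We consider three approximations. Let $B$ be a ball centred at $0$, and let $V\in L^\infty$ be real and supported in $B$. Let $g_j(y,z)$ be measurable, zero for $y\notin B$, and admissible in $z$, with
$$|g_j(y,z)-g_j(y,z')|\le C(1+|z|+|z'|)^{2\sigma}|z-z'|.$$
Here $\sigma\ge0$, and $\sigma<2$ if $d=3$. This is the whole energy-subcritical range. The first two models are the local equations
$$i\partial_tu=-\Delta u+\kappa|u|^{p-2}u+\frac1{\ell\varepsilon^d}\sum_j\Big[V\Big(\frac{x-y_j}\varepsilon\Big)u+g_j\Big(\frac{x-y_j}\varepsilon,\frac u\ell\Big)\Big], \tag{2}$$
with $V$ tuned as in the linear theory [4].

**(R2)** Here $d=2$ and $\int V=-1$. We set $\psi=1$ and
$$\ell=\frac1{2\pi}\log\frac1\varepsilon+\langle V,G_0*V\rangle.$$

**(R3)** Here $d=3$ and $\ell=1/\varepsilon$. We assume that $-\Delta+V\ge0$ has a zero-energy resonance, that is, a nonzero solution $\psi\in\dot H^1$ of $(-\Delta+V)\psi=0$. Since $|\psi|$ also minimizes the form, Harnack's inequality shows that $\psi$ is unique up to a factor and can be taken positive. By the maximum principle $\psi\ge c/|x|$ at infinity. As $\psi=-G_0*(V\psi)$, we may normalize $\int V\psi=-1$.

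In both cases the effective nonlinearities are
$$f_j(z)=\int_B\psi(y)\,g_j(y,\psi(y)z)\,dy. \tag{3}$$

**(G)** The third model lives on the square metric grid $\mathcal G_\varepsilon\subset\mathbb R^2$ with vertices $\varepsilon\mathbb Z^2$. Take vertices $y_j^\varepsilon\to y_j$, any admissible $f_j$, and $\ell=\frac1{2\pi}(\log(\sqrt8/\varepsilon)+\gamma)$. The equation on the edges is $i\partial_tu=-2u''+\kappa|u|^{p-2}u$. The function $u$ is continuous, and its outgoing derivatives satisfy
$$\varepsilon\ell\sum_eu_e'(y_j^\varepsilon)=-u(y_j^\varepsilon)+f_j\big(u(y_j^\varepsilon)/\ell\big).$$
Kirchhoff conditions hold at all other vertices.

We identify a function $u$ on the grid with $u\circ\pi_\varepsilon$ on $\mathbb R^2$. For $n\in\mathbb Z^2$ and $x\in[0,1)^2$, the map $\pi_\varepsilon$ sends $\varepsilon(n+x)$ to $\varepsilon(n+(2x_1,0))$ if $x_1<\frac12$, and to $\varepsilon(n+(0,2x_1-1))$ otherwise. Thus $\|u\|_r^r=\frac\varepsilon2\int_{\mathcal G_\varepsilon}|u|^r$.

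The following notation covers all three models.

- In (R2) and (R3): $X_\varepsilon=H^1(\mathbb R^d)$, $\mathfrak a_\varepsilon[u]=\|\nabla u\|_2^2$, and $\tau_ju(y)=u(y_j+\varepsilon y)/\ell$.
- In (G): $X_\varepsilon=H^1(\mathcal G_\varepsilon)$, $\mathfrak a_\varepsilon[u]=\varepsilon\int_{\mathcal G_\varepsilon}|u'|^2$, and $\tau_ju=u(y_j^\varepsilon)/\ell$. The set $B$ is one point of unit measure, and $V=-1$, $\psi=1$, $g_j=f_j$.

Write $\|\cdot\|_B$ for the norm of $L^{2\sigma+2}(B)$, which in (G) is the modulus. With $\Phi_j(y,z)=2\int_0^{|z|}g_j(y,s)\,ds$, the quadratic form and the energy are
$$\mathfrak h_\varepsilon[u]=\mathfrak a_\varepsilon[u]+\ell\sum_j\int_BV|\tau_ju|^2,\qquad E_\varepsilon(u)=\mathfrak h_\varepsilon[u]+\sum_j\int_B\Phi_j(y,\tau_ju)+\frac{2\kappa}p\|u\|_p^p.$$
We say that $u_\varepsilon\in X_\varepsilon$ *converges in energy* to $u\in X$, written $u_\varepsilon\Rightarrow u$, if $u_\varepsilon\to u$ in $L^2$ and $\mathfrak h_\varepsilon[u_\varepsilon]\to\mathfrak h[u]$.

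**Theorem 2 (main theorem).** *In each of (R2), (R3) and (G), every $u_0\in X$ is a limit in energy. Let $u_\varepsilon$ be the solutions with data $u_\varepsilon(0)\Rightarrow u_0$, let $u$ solve (P) with datum $u_0$, and let $T<T^*$. Then for small $\varepsilon$ the solution $u_\varepsilon$ exists on $[0,T]$, and*
$$\sup_{t\in[0,T]}\Big(\|u_\varepsilon-u\|_2+\big|\mathfrak h_\varepsilon[u_\varepsilon]-\mathfrak h[u]\big|+\sum_j\|\tau_ju_\varepsilon-(Qu)_j\psi\|_B\Big)\longrightarrow0.$$

For example, with $V$ as in (R3) and $W$ real, bounded and supported in $B$, the cubic equation
$$i\partial_tu=-\Delta u+\varepsilon^{-2}V(x/\varepsilon)u+\varepsilon W(x/\varepsilon)|u|^2u$$
converges to the point NLS with $f(q)=\big(\int W\psi^4\big)|q|^2q$.

We do not prove a rate. The assumption $-\Delta+V\ge0$ in (R3) is needed for the forms $\mathfrak h_\varepsilon$ to be uniformly bounded below.

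For ground states, let $d=2$, $\kappa=-1$ and $2<p<4$. Let $e_0(\mu)<0$ be the minimum of $E_0(u)=\|\nabla u\|_2^2-\frac2p\|u\|_p^p$ at mass $\|u\|_2^2=\mu>0$, and call its minimizers *solitons*. For a finite nonempty $\mathcal V\subset\mathbb Z^2$ and $2<r<4$, put
$$\mathcal E_\varepsilon(u)=\mathfrak a_\varepsilon[u]-\frac2p\|u\|_p^p-b_\varepsilon\sum_{v\in\mathcal V}|u(\varepsilon v)|^r,\qquad K=\sup_{0\ne U\in H^1(\mathcal G_1)}\frac{\sum_{v\in\mathcal V}|U(v)|^r}{\|U\|_2^{r-2}\,\mathfrak a_1[U]}.$$
The functional $\mathcal E_\varepsilon$ is $2\varepsilon$ times that of [5], with $\alpha=\frac12$ and $\beta=rb_\varepsilon/(2\varepsilon)$. It has ground states of every mass [5, Theorem 1.3].

**Theorem 3.** *(a) Let $b_\varepsilon>0$ be arbitrary, and let $u_\varepsilon$ be ground states of $\mathcal E_\varepsilon$ of mass $\mu$. Every sequence $\varepsilon\to0$ has a subsequence along which one of the following holds:*

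1. *up to translations, the piecewise affine extensions of $u_\varepsilon$ converge in $H^1(\mathbb R^2)$ to a soliton;*
2. *$|u_\varepsilon|^2\rightharpoonup\mu\delta_0$ as measures.*

*The constant $K$ is finite. Put $\vartheta_\varepsilon=Kb_\varepsilon(\sqrt\mu/\varepsilon)^{r-2}$. The first case occurs if $\limsup\vartheta_\varepsilon<1$, and the second if $\liminf\vartheta_\varepsilon>1$.*

*(b) In model (G), assume $F_j(z)\ge-C(1+|z|^2)$. Let $e_\varepsilon(\mu)$ and $e(\mu)$ be the infima of $E_\varepsilon$ and $E$ at mass $\mu$. Then $e_\varepsilon(\mu)\to e(\mu)<e_0(\mu)$. If $u_\varepsilon$ has mass $\mu$ and $E_\varepsilon(u_\varepsilon)-e_\varepsilon(\mu)\to0$, then a subsequence converges in energy to a minimizer $u$ of $E$, and $Qu\ne0$.*

So the question in [5] has a negative answer for every scaling of the coupling. A point nonlinearity does appear after the logarithmic renormalization in (G).

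**Method.** We replace the Volterra equation for the charges by a resolvent bound, in the spirit of Kato smoothing [16]. We then show that the singular linear and nonlinear terms converge together in a sense modelled on Mosco convergence [18]. The compactness and time-reversal scheme of Section 3 is classical [9, Chapter 3]. It was used for one-dimensional concentrated nonlinearities in [15, 17].

## 2. Stability for the point model

By (1), for large real $\zeta$,
$$(H+\zeta)\sum_jq_jG_\zeta(\cdot-y_j)=Q^*\Gamma(\zeta)q.$$
By analytic continuation, for all nonreal $\zeta$ the matrix $\Gamma(\zeta)$ is invertible and
$$Q(H+\zeta)^{-1}Q^*=\Gamma(\zeta)^{-1}.$$
The off-diagonal entries of $\Gamma(\zeta)$ are bounded on $|\zeta|\ge1$, while $|\theta(\zeta)|\to\infty$ as $|\zeta|\to\infty$. Hence
$$\delta(\eta):=\sup_{|\operatorname{Im}\zeta|\ge\eta}\|\Gamma(\zeta)^{-1}\|$$
is finite for $\eta>0$ and tends to $0$ as $\eta\to\infty$.

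Let $U(t)=e^{-itH}$, and define $a\in(2,\infty)$ by $2/a=d(\frac12-\frac1p)$. We use the Christ–Kiselev lemma [11]: if an operator $\int\mathcal K(t,t')\varphi(t')\,dt'$ is bounded from Banach-valued $L^\alpha$ to Banach-valued $L^\beta$, with $\alpha<\beta$, then restricting the integral to $t'<t$ increases its norm by at most a factor $C(\alpha,\beta)$.

**Lemma 4.** *Let $T\le1$, and let $w\in L^\infty(0,T;X)\cap W^{1,\infty}(0,T;X^*)$ solve*
$$i\partial_tw=Hw+Q^*k+n+n_0,$$
*with $k,n,n_0$ bounded in $\mathbb C^N$, $L^{p'}$, $L^2$ respectively. Put $R=\|w(0)\|_2+\|n\|_{L^{a'}L^{p'}}+\|n_0\|_{L^1L^2}$. Then*
$$\|Qw\|_{L^2}\le C\delta(1/T)\|k\|_{L^2}+CR,\qquad \|w\|_{L^\infty L^2}+\|w\|_{L^aL^p}\le C(\|k\|_{L^2}+R).$$

*Proof. Step 1: Laplace transform.* Extend the sources by zero and $w$ by $U(t-T)w(T)$ for $t>T$. Take Laplace transforms on the line $\operatorname{Re}s=1/T$. With $\zeta=-is$,
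$$Q\hat w=-\Gamma(\zeta)^{-1}\hat k-Q(H+\zeta)^{-1}\big(iw(0)+\hat n+\hat n_0\big). \tag{4}$$
When $R=0$, Plancherel's theorem gives the first estimate.

*Step 2: smoothing.* For $k\in C_c^\infty(0,1)$ let $w=-i\int_0^tU(t-t')Q^*k\,dt'$. An integration by parts shows that $w\in C([0,1];X)$. By Step 1,
$$\|w(1)\|_2^2=2\operatorname{Im}\int_0^1\langle Qw,k\rangle\,dt\le C\|k\|_{L^2}^2.$$
By duality, $\|QU(t)v\|_{L^2(0,1)}\le C\|v\|_2$ for $v\in X$. Summing over unit intervals gives
$$\|e^{-t}QU(t)v\|_{L^2(0,\infty)}\le C\|v\|_2. \tag{5}$$

*Step 3: Strichartz estimate.* We claim that
$$\|U(t)v\|_{L^a(0,1;L^p)}\le C\|v\|_2. \tag{6}$$
For $d=3$ and $2<p<3$, this is proved in [12] on the absolutely continuous subspace, for arbitrary centres. The complement of that subspace is spanned by finitely many eigenfunctions, which lie in $X\subset L^p$.

For $d=2$ and $v\in X$, the function $w=U(t)v$ satisfies $i\partial_tw=-\Delta w-\sum_jq_j\delta_{y_j}$ in distributions. Here $q=Qw$ is controlled by (5). For $\nu>0$, polar coordinates and Plancherel give
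$$\Big\|\int_0^1e^{(\nu-it)\Delta}\delta_{y_j}\,q_j(t)\,dt\Big\|_2^2\le\frac1{4\pi^2}\int_{\mathbb R^2}\Big|\int_0^1e^{it|\xi|^2}q_j(t)\,dt\Big|^2d\xi\le\frac12\|q_j\|_{L^2(0,1)}^2.$$
The free Strichartz estimate and the Christ–Kiselev lemma now give $\|e^{\nu\Delta}w\|_{L^aL^p}\le C\|v\|_2$, uniformly in $\nu$. Letting $\nu\to0$ proves (6).

*Step 4.* The projection $\Pi=\mathbf 1_{H\le\Lambda}$ maps $X^*$ to $X$. Write Duhamel's formula for $\Pi w$. Compose (6) with the duals of (5) and (6), and use the Christ–Kiselev lemma with $a'<2<a$. For $n_0$ use Minkowski's inequality. This gives the $L^aL^p$ bound, and the dual estimates alone give the $L^\infty L^2$ bound. The constants do not depend on $\Lambda$, so the second estimate follows.

In the same way, $z=\Pi\big[U(t)w(0)-i\int_0^tU(t-t')(n+n_0)\,dt'\big]$ satisfies $\|e^{-t}Qz\|_{L^2(0,\infty)}\le CR$. As $\Lambda\to\infty$, $Q\hat z$ converges pointwise to the last term of (4). By Fatou's lemma, that term has $L^2$ norm at most $CR$ on the line $\operatorname{Re}s=1/T$. Plancherel's theorem gives the first estimate. ∎

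**Corollary 5.** *Let $u$ be a weak solution of (P) on $[0,T]$, and let $\tilde u$ be a weak solution with an added source $n_0\in L^\infty L^2$. Suppose both are bounded by $M$ in $X$. Then $w=\tilde u-u$ satisfies*
$$\|w\|_{L^\infty L^2}+\|w\|_{L^aL^p}+\|Qw\|_{L^2}\le C_{M,T}\big(\|w(0)\|_2+\|n_0\|_{L^1L^2}\big).$$
*In particular weak solutions are unique, forward and (by conjugation) backward in time.*

*Proof.* Lemma 4 applies with $|k|\le C_M|Qw|$ and $\|n\|_{p'}\le C_M\|w\|_p$. If $T$ is small in terms of $M$, its first estimate gives $\|Qw\|_{L^2}\le C_MR$. Its second estimate then gives
$$\|n\|_{L^{a'}L^{p'}}\le C_MT^{1-2/a}R\le R/2.$$
This proves the claim for small $T$. Iterate for general $T$. ∎

## 3. A convergence principle

A *system* $(X,P)$ consists of a Hilbert space $X$ continuously embedded in $L^2(\mathbb R^d)$, not necessarily densely, and a phase-invariant $P\in C^1(X;\mathbb R)$. We write $dP(u)v=2\operatorname{Re}\langle v,\mathcal N(u)\rangle$, and require $\mathcal N:X\to X^*$ to be Lipschitz on bounded sets. The energy is $E(u)=\|u\|_X^2-\lambda\|u\|_2^2+P(u)$, and the equation is
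$$i\frac d{dt}\langle v,u\rangle=(v,u)_X-\lambda\langle v,u\rangle+\langle v,\mathcal N(u)\rangle,\qquad v\in X. \tag{7}$$

Weak solutions conserve mass, since $\frac d{dt}\|u\|_2^2=2\operatorname{Re}\langle u,\partial_tu\rangle=0$. If $\|u\|_X\le M$, testing with $u(t)-u(t')$ gives
$$\|u(t)-u(t')\|_2^2\le C_M|t-t'|. \tag{8}$$
We call the system *well posed* if weak solutions are unique and every datum has a maximal, energy-conserving solution in $C([0,T^*);X)$ whose norm tends to infinity when $T^*<\infty$.

Consider systems $(X_\varepsilon,P_\varepsilon)$ with norms $\|\cdot\|_\varepsilon$. Write $u_\varepsilon\rightharpoonup u$ if $\|u_\varepsilon\|_\varepsilon$ is bounded and $u_\varepsilon\to u$ in $L^2_{\rm loc}$. Write $u_\varepsilon\Rightarrow u$ if $u_\varepsilon\to u$ in $L^2$ and $\|u_\varepsilon\|_\varepsilon\to\|u\|_X$. The systems *converge* to $(X,P)$ if the following hold along every sequence $\varepsilon\to0$.

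- **(C0)** If $\|u\|_\varepsilon\le M$, then $\|u\|_2+\|\mathcal N_\varepsilon(u)\|_{X_\varepsilon^*}\le C_M$.
- **(C1)** Every bounded sequence has a subsequence with $u_\varepsilon\rightharpoonup u\in X$. Whenever $u_\varepsilon\rightharpoonup u$, we have $\|u\|_X\le\liminf\|u_\varepsilon\|_\varepsilon$.
- **(C2)** For every $v\in X$ there are $v_\varepsilon\Rightarrow v$.
- **(C3)** If $u_\varepsilon\rightharpoonup u$ and $v_\varepsilon\Rightarrow v$, then $\langle v_\varepsilon,\mathcal N_\varepsilon(u_\varepsilon)\rangle\to\langle v,\mathcal N(u)\rangle$. If also $u_\varepsilon\to u$ in $L^2$, then $P_\varepsilon(u_\varepsilon)\to P(u)$.

Applying (C1) to $v_\varepsilon+zu_\varepsilon$ and letting $z\to0$ along each ray in $\mathbb C$ gives
$$(v_\varepsilon,u_\varepsilon)_\varepsilon\to(v,u)_X\qquad\text{if }v_\varepsilon\Rightarrow v,\ u_\varepsilon\rightharpoonup u. \tag{9}$$

**Lemma 6.** *Assume the systems converge. Let $u_\varepsilon$ be uniformly bounded, energy-conserving solutions on $[0,T_\varepsilon]$, with $T_\varepsilon\to T_0\in[0,\infty)$ and $u_\varepsilon(0)\Rightarrow u_0$. Along a subsequence there is a weak solution $w$ on $[0,T_0]$, with $w(0)=u_0$, such that whenever $[0,T_\varepsilon]\ni t_\varepsilon\to t$,*
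$$u_\varepsilon(t_\varepsilon)\to w(t)\ \text{ in }L^2,\qquad \|u_\varepsilon(t_\varepsilon)\|_\varepsilon^2\to\|w(t)\|_X^2+E(u_0)-E(w(t)).$$
*In particular $E(w(t))\le E(u_0)$.*

*Proof.* Extend $u_\varepsilon$ as a constant after $T_\varepsilon$. By (C0), estimate (8) is uniform in $\varepsilon$. By (C1) and Arzelà–Ascoli, a subsequence converges in $L^2_{\rm loc}$, uniformly in time. The limit $w$ is bounded and weakly continuous in $X$.

Test the time-integrated equation with $v_\varepsilon\Rightarrow v$. By (9), (C3) and dominated convergence, $w$ is a weak solution. It therefore conserves mass, so $\|u_\varepsilon(t_\varepsilon)\|_2\to\|w(t)\|_2$. This upgrades the convergence to $L^2$.

Now (C3) gives $P_\varepsilon(u_\varepsilon(t_\varepsilon))\to P(w(t))$, while $E_\varepsilon(u_\varepsilon(t_\varepsilon))=E_\varepsilon(u_\varepsilon(0))\to E(u_0)$. This gives the limit of the norms. The last claim follows from (C1). ∎

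**Proposition 7.** *Let well-posed systems converge to a well-posed system. Let $u_\varepsilon,u$ be solutions with $u_\varepsilon(0)\Rightarrow u(0)$, and let $T<T^*$. Then $u_\varepsilon$ exists on $[0,T]$ for small $\varepsilon$, and $u_\varepsilon(t_\varepsilon)\Rightarrow u(t)$ whenever $t_\varepsilon\to t$ in $[0,T]$.*

*Proof.* Put $M=1+\max_{[0,T]}\|u\|_X$. Let $T_\varepsilon\le T$ be the largest time up to which $\|u_\varepsilon\|_\varepsilon\le M$. Either $T_\varepsilon=T$ or $\|u_\varepsilon(T_\varepsilon)\|_\varepsilon=M$.

Every subsequence has a further subsequence to which Lemma 6 applies. Uniqueness gives $w=u$, and conservation of $E(u)$ then gives $u_\varepsilon(t_\varepsilon)\Rightarrow u(t)$. The choice $t_\varepsilon=T_\varepsilon$ excludes $\|u_\varepsilon(T_\varepsilon)\|_\varepsilon=M$ for small $\varepsilon$. ∎

**Proposition 8.** *Suppose that $X$ embeds compactly in $L^2_{\rm loc}$, that $\mathcal N$ is weakly sequentially continuous, and that $P$ is uniformly continuous for the $L^2$ distance on bounded subsets of $X$. If weak solutions are unique in both time directions, then the system is well posed.*

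*Proof.* Let $X_\varepsilon$ be the spectral subspace for $[0,1/\varepsilon]$ of the operator associated with $(\cdot,\cdot)_X$, and let $P_\varepsilon=P|_{X_\varepsilon}$. These systems converge to $(X,P)$. For them, (7) is a locally Lipschitz ODE conserving mass and energy.

Start from the projection of $u_0$, where $\|u_0\|_X\le M$. As long as the norm is at most $M+1$, estimate (8) gives
$$\big|\|u_\varepsilon(t)\|_X^2-\|u_\varepsilon(0)\|_X^2\big|=|P(u_\varepsilon(t))-P(u_\varepsilon(0))|<1\qquad(|t|\le t_M),$$
with $t_M>0$ depending only on $M$. So the norm stays below $M+1$ for $|t|\le t_M$. Lemma 6, which holds in both time directions, gives a weak solution $w$ with $E(w(t))\le E(u_0)$.

For $|t|\le\min(t_M,t_{M+1})$, repeat the construction from $w(t)$ in the opposite direction. By uniqueness, $E(u_0)\le E(w(t))$. So energy is conserved and $\|w(t)\|_X$ is continuous. Hence $w$ is continuous in $X$. The existence time depends only on $M$, which gives the blow-up alternative. ∎

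**Proof of Theorem 1.** The map $Q$ is weakly continuous, and $X\subset L^r$ for some $r>p$. With interpolation and Corollary 5, this verifies the hypotheses of Proposition 8. Continuous dependence is Proposition 7 with $X_\varepsilon=X$.

Now assume $Hu_0+\mathcal N(u_0)\in L^2$, and let $T<T^*$. The constant function $u_0$ solves (P) with an $L^2$ source, so Corollary 5 gives $\|u(h)-u_0\|_2\le Ch$. Apply the corollary again, with $\tilde u=u(\cdot+h)$. The resulting bounds on difference quotients show that $k=f(Qu)\in H^1(0,T)$ and $n=\kappa|u|^{p-2}u\in W^{1,a}(0,T;L^{p'})$. Differentiating Duhamel's formula in $X^*$ gives
$$i\partial_tu(t)=U(t)\big(Hu_0+\mathcal N(u_0)\big)+\int_0^tU(t-t')\big(Q^*\dot k+\dot n\big)(t')\,dt'.$$
By the duals of (5) and (6), the right side is continuous in $L^2$. ∎

## 4. Three facts about the grid

### 4.1 Interpolation

Cut each square along a diagonal, and let $\mathcal Au$ be the piecewise affine interpolation of the vertex values of $u$, as in [5, 13]. Writing $du$ for the increment along an edge, we have
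$$\langle\nabla\mathcal Av,\nabla\mathcal Au\rangle=\sum_{\rm edges}\overline{dv}\,du=\mathfrak a_\varepsilon(\mathcal Av|_{\mathcal G_\varepsilon},u). \tag{10}$$
On a square $S$, both $u\circ\pi_\varepsilon$ and $\mathcal Au$ take values in the convex hull of $u(\partial S)$. This set has diameter at most $2(\varepsilon\int_{\partial S}|u'|^2)^{1/2}$. Summing over squares, and using Cauchy–Schwarz in (10), we get
$$\|u-\mathcal Au\|_r\le C\varepsilon^{2/r}\mathfrak a_\varepsilon[u]^{1/2}\quad(2\le r<\infty),\qquad\|\nabla\mathcal Au\|_2^2\le\mathfrak a_\varepsilon[u]. \tag{11}$$

### 4.2 Uniqueness at fixed $\varepsilon$

Let $L$ be the operator of the form $\mathfrak a_\varepsilon$, let $Y:H^1(\mathcal G_\varepsilon)\to\ell^2(\varepsilon\mathbb Z^2)$ be restriction to the vertices, and let $J$ be the adjacency operator. Put $z=\varepsilon\sqrt{\zeta/2}$. On an edge $vv'$, parametrized by $t\in[0,1]$, the function $u=(L+\zeta)^{-1}Y^*c$ equals
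$$\frac{u(v)\sinh(z(1-t))+u(v')\sinh(zt)}{\sinh z}. \tag{12}$$
The vertex conditions $-\varepsilon\sum_eu_e'(v)=c_v$ therefore give
$$Y(L+\zeta)^{-1}Y^*=\frac{\sinh z}z\,(4\cosh z-J)^{-1}. \tag{13}$$

The spectrum of $J$ is $[-4,4]$, and for real $\alpha$,
$$\Big|\frac{\sinh z}{\cosh z-\cos\alpha}\Big|=\frac12\Big|\coth\frac{z+i\alpha}2+\coth\frac{z-i\alpha}2\Big|\le1+\frac2{\operatorname{Re}z}.$$
Since $|\operatorname{Im}z^2|\le2|z|\operatorname{Re}z$, the norm of (13) tends to zero as $|\operatorname{Im}\zeta|\to\infty$, uniformly in $\operatorname{Re}\zeta$. By the resolvent identity,
$$\|(L+\zeta)^{-1}Y^*\|^2\le|\operatorname{Im}\zeta|^{-1}\|Y(L+\zeta)^{-1}Y^*\|.$$
So, with $Zu=(u,Yu)\in L^2\oplus\ell^2$, the norm of $Z(L+\zeta)^{-1}Z^*$ tends to zero in the same sense.

Let $w$ be the difference of two weak solutions of (G) with the same datum. Because $H^1(\mathcal G_\varepsilon)\subset L^\infty$, it solves $i\partial_tw=Lw+Z^*k$ with $\|k\|\le C\|Zw\|$. The Laplace transform on $\operatorname{Re}s=\eta$, as in Step 1 of Lemma 4, gives for large $\eta$
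$$\|e^{-\eta t}Zw\|_{L^2(0,T)}\le\tfrac12\|e^{-\eta t}Zw\|_{L^2(0,T)}.$$
Hence $w=0$. Backward uniqueness follows by conjugation.

### 4.3 The Green function

Let $G^\varepsilon=(L+\lambda)^{-1}Y^*\delta_0$. We claim that
$$G^\varepsilon(0)=\ell-\theta(\lambda)+o(1),\qquad G^\varepsilon(x_\varepsilon)\to G_\lambda(x)\ \text{ if }x_\varepsilon\to x\ne0,\qquad G^\varepsilon\to G_\lambda\ \text{ in }L^r\ \ (2\le r<\infty). \tag{14}$$

Take $\zeta=\lambda$ in (13). By the classical formula for the square lattice, the diagonal entry of $(4c-J)^{-1}$ is $\mathbf K(1/c)/(2\pi c)$ for $c>1$. Here $\mathbf K$ is the complete elliptic integral, and $\mathbf K(k)=\log(4/\sqrt{1-k^2})+o(1)$ as $k\to1$. So $G^\varepsilon(0)=\frac1{2\pi}\log(4/z)+o(1)$, which is the first claim.

Put $\omega_\varepsilon(\xi)=4\varepsilon^{-2}\sum_i\sin^2(\varepsilon\xi_i/2)$ and $\lambda_\varepsilon=4\varepsilon^{-2}(\cosh z-1)$, so that $\lambda_\varepsilon\to\lambda$. At vertices, (13) reads
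$$G^\varepsilon(x)=\frac{\sinh z}z\int_0^\infty e^{-\lambda_\varepsilon t}p_t^\varepsilon(x)\,dt,\qquad p_t^\varepsilon(x)=\frac1{4\pi^2}\int_{[-\pi/\varepsilon,\pi/\varepsilon]^2}e^{ix\cdot\xi-t\omega_\varepsilon(\xi)}\,d\xi.$$
On this square $\omega_\varepsilon\ge c|\xi|^2$, so $p^\varepsilon_t(x_\varepsilon)$ converges to the heat kernel. Two periodic integrations by parts give
$$|x|^2|p_t^\varepsilon(x)|\le C\int(t+t^2|\xi|^2)e^{-ct|\xi|^2}d\xi\le C.$$
Dominated convergence gives the second claim at vertices, together with the bound $|G^\varepsilon(x)|\le C|x|^{-2}$.

The Hausdorff–Young inequality, applied to $(\lambda_\varepsilon+\omega_\varepsilon)^{-1}$, bounds $\varepsilon^2\sum_x|G^\varepsilon(x)|^r$ uniformly for every $2\le r<\infty$. Formula (12) transfers these facts to the edges. Vitali's theorem and the tail bound give the third claim.

## 5. Proof of Theorem 2

Put $\|u\|_\varepsilon^2=\mathfrak h_\varepsilon[u]+\lambda\|u\|_2^2$ and $P_\varepsilon=E_\varepsilon-\mathfrak h_\varepsilon$. We show that $\|\cdot\|_\varepsilon$ is a norm for small $\varepsilon$, and verify (C0)–(C3).

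Write $\Gamma=\Gamma(\lambda)$, $\mathfrak b[u]=\mathfrak a_\varepsilon[u]+\lambda\|u\|_2^2$ and $\rho=-V\psi$. Then $\int_B\rho=1$. Also $\int_B\rho\psi>0$: it equals $\|\nabla\psi\|_2^2$ in (R3) and $1$ otherwise. Define functionals $m_j$ and real functions $G_j^\varepsilon\in X_\varepsilon$ by
$$m_j(u)=\ell\int_B\rho\,\tau_ju=\mathfrak b(G_j^\varepsilon,u).$$

**Lemma 9.** *The following hold in all three models as $\varepsilon\to0$.*

*(i) $G_j^\varepsilon\to G_\lambda(\cdot-y_j)$ in $L^r$ for $2\le r<p_*$.*

*(ii) There is a bounded $\psi_1$ on $B$ with $\int_B\rho\psi_1=0$ such that, uniformly on $B$,*
$$\ell\,\tau_jG_k^\varepsilon=\delta_{jk}(\ell\psi+\psi_1)-\Gamma_{jk}+o(1).$$

*(iii) If $m_j(\phi)=0$ for all $j$, then $\ell\|\tau_j\phi\|_B^2\le C\mathfrak b[\phi]$ and $c\,\mathfrak b[\phi]\le\|\phi\|_\varepsilon^2\le C\mathfrak b[\phi]$.*

*Proof.* In (G), parts (i) and (ii) are (14), with $\psi_1=0$. Part (iii) is trivial because $\tau_j\phi=0$.

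In (R2) and (R3),
$$G_k^\varepsilon(x)=\int_BG_\lambda(x-y_k-\varepsilon y)\rho(y)\,dy.$$
This gives (i), and (ii) for $j\ne k$. For $j=k$, insert $G_\lambda=G_0-\theta(\lambda)+o(1)$. In (R3) we have $G_0*\rho=\psi$, so $\psi_1=0$. In (R2) we get $\psi_1=G_0*\rho-\langle\rho,G_0*\rho\rangle$.

For (iii) in (R2), apply the Poincaré–Sobolev inequality on $B$ under the constraint $\int\rho\,\tau_j\phi=0$. It gives $\ell^2\|\tau_j\phi\|_B^2\le C\|\nabla\phi\|_2^2$. The potential term in $\mathfrak h_\varepsilon[\phi]$ is then $O(\ell^{-1})\|\nabla\phi\|_2^2$, which proves (iii).

In (R3), the embedding $\dot H^1\subset L^6$ and scaling give $\ell\|\tau_j\phi\|_B^2\le C\|\nabla\phi\|_2^2$, and hence the upper bound. On $\dot H^1$, the nonnegative form $\int|\nabla\varphi|^2+V|\varphi|^2$ is a compact perturbation of the identity with kernel $\mathbb C\psi$. Orthogonality to $\psi$ in $\dot H^1$ means $\int\rho\varphi=0$. So for some $c_0\in(0,1)$,
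$$-\int V|\varphi|^2\le(1-c_0)\|\nabla\varphi\|_2^2\qquad\text{if }\int\rho\varphi=0.$$
Choose smooth $\chi_0,\dots,\chi_N$ with $\sum\chi_j^2=1$, where for $j\ge1$ the function $\chi_j$ is compactly supported and equals $1$ near $y_j$. Apply the rescaled inequality to each $\chi_j\phi$, $j\ge1$. With $C_0=\sup\sum_j|\nabla\chi_j|^2$, this gives
$$-\ell\sum_j\int_BV|\tau_j\phi|^2\le(1-c_0)\big(\|\nabla\phi\|_2^2+C_0\|\phi\|_2^2\big).$$
The constant $C_0$ depends only on the centres, so we may assume $\lambda\ge C_0$. The lower bound follows. ∎

**Step 1: approximate charges.** By (ii), the matrix $m_j(G_k^\varepsilon)=\ell\delta_{jk}\int\rho\psi+O(1)$ is invertible for small $\varepsilon$. So each $u\in X_\varepsilon$ has a unique decomposition
$$u=\phi+\sum_kq_kG_k^\varepsilon,\qquad m_1(\phi)=\dots=m_N(\phi)=0. \tag{15}$$
Put $[u]=\mathfrak b[\phi]^{1/2}+|q|$. By (ii) and (iii), uniformly in $u$,
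$$\|\tau_ju-q_j\psi\|_B\le o(1)[u]. \tag{16}$$

**Step 2: cancellation of the divergent terms.** By definition,
$$(G_k^\varepsilon,u)_\varepsilon=m_k(u)+\sum_j\int_BV\,(\ell\tau_jG_k^\varepsilon)\,\tau_ju.$$
The term $\ell\psi$ in (ii) cancels $m_k(u)=-\ell\int V\psi\,\tau_ku$ exactly. Use (16) in the remaining terms, together with $\int\rho=1$ and $\int\rho\psi_1=0$. The result is
$$(G_k^\varepsilon,u)_\varepsilon=(\Gamma q)_k+o(1)[u]. \tag{17}$$
Applying this to $\phi$ and to $u-\phi$ gives
$$\|u\|_\varepsilon^2=\|\phi\|_\varepsilon^2+\langle q,\Gamma q\rangle+o(1)[u]^2.$$
By (iii), $\|u\|_\varepsilon$ and $[u]$ are therefore equivalent, uniformly for small $\varepsilon$. By (i), Sobolev's inequality and, on the grid, (11),
$$\|u\|_r\le C_r\|u\|_\varepsilon\qquad(2\le r<p_*). \tag{18}$$
Estimates (16) and (18) give (C0).

**Step 3: (C1) and (C2).** Let $\|u_\varepsilon\|_\varepsilon$ be bounded, with components $\phi_\varepsilon,q^\varepsilon$ in (15). Along a subsequence, $q^\varepsilon\to q$, and $\phi_\varepsilon$ converges weakly in $H^1(\mathbb R^d)$ to some $\phi$. On the grid this refers to $\mathcal A\phi_\varepsilon$. Hence
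$$u_\varepsilon\rightharpoonup u=\phi+\sum_kq_kG_\lambda(\cdot-y_k)\in X.$$
The decomposition of $u$ is unique. So, by (16), along whole sequences,
$$u_\varepsilon\rightharpoonup u\quad\text{implies}\quad q^\varepsilon\to Qu\ \text{ and }\ \|\tau_ju_\varepsilon-(Qu)_j\psi\|_B\to0. \tag{19}$$

Let $v=\chi+\sum c_kG_\lambda(\cdot-y_k)$, where $\chi\in C_c^\infty$ vanishes near the centres. Such $v$ are dense in $X$, since points have zero capacity. Put $v_\varepsilon=\chi+\sum c_kG_k^\varepsilon$, restricting $\chi$ to the grid in (G). For small $\varepsilon$ we have $\tau_j\chi=0$, and hence $\mathfrak b(\chi,G_k^\varepsilon)=0$. Therefore
$$(\chi,u_\varepsilon)_\varepsilon=\mathfrak b(\chi,\phi_\varepsilon)\to\langle\nabla\chi,\nabla\phi\rangle+\lambda\langle\chi,\phi\rangle.$$
On the grid, this limit follows from (10), from $\mathfrak a_\varepsilon[\chi-\mathcal A\chi]\to0$, and from $\mathcal A\chi\to\chi$ in $H^1$.

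Together with (17), we get $(v_\varepsilon,u_\varepsilon)_\varepsilon\to(v,u)_X$ whenever $u_\varepsilon\rightharpoonup u$. Taking $u_\varepsilon=v_\varepsilon$ shows that $v_\varepsilon\Rightarrow v$. Cauchy–Schwarz and density now give the inequality in (C1). A diagonal argument gives (C2).

**Step 4: (C3).** We have
$$\langle v,\mathcal N_\varepsilon(u)\rangle=\sum_j\int_B\overline{\tau_jv}\,g_j(y,\tau_ju)+\kappa\int\bar v|u|^{p-2}u.$$
Let $u_\varepsilon\rightharpoonup u$ and $v_\varepsilon\Rightarrow v$. By (19), the Lipschitz bound on $g_j$ and (3), the sum converges to $\langle Qv,f(Qu)\rangle$. Likewise $\int_B\Phi_j(y,\tau_ju_\varepsilon)\to F_j((Qu)_j)$.

By (18) and interpolation, $v_\varepsilon\to v$ in $L^p$, while $u_\varepsilon$ is bounded in $L^p$ and converges in $L^p_{\rm loc}$. So the last integral converges. If $u_\varepsilon\to u$ in $L^2$, the convergence also holds in $L^p$. This proves (C3).

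**Step 5: conclusion.** For fixed $\varepsilon$, equation (2) has a bounded potential and a local energy-subcritical nonlinearity. It is therefore well posed in $H^1$ [9, Theorem 4.3.1]. Model (G) is well posed by Section 4.2 and Proposition 8.

Proposition 7 now applies. Together with (19), it gives convergence of all three terms in Theorem 2 along every $t_\varepsilon\to t$. Since $u\in C([0,T];X)$, the convergence is uniform on $[0,T]$. ∎

## 6. Proof of Theorem 3

We use the following standard facts [9, 10]. There is a positive smooth soliton $S_\mu$ that decays exponentially with its derivatives. The function $e_0$ is continuous on $[0,\infty)$. Minimizing sequences for $e_0(\mu)$ are precompact in $H^1$ up to translations.

### Part (a)

The grid Gagliardo–Nirenberg inequalities of [2] (see [5, Lemma 2.2]) read, in our normalization,
$$\|u\|_s\le C_s\|u\|_2^{2/s}\mathfrak a_\varepsilon[u]^{1/2-1/s}\quad(2<s<\infty),\qquad\|u\|_\infty^2\le C\varepsilon^{-1}\|u\|_2\,\mathfrak a_\varepsilon[u]^{1/2}.$$
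They imply
$$\|u\|_\infty\le C_\nu(\|u\|_2/\varepsilon)^\nu\,\mathfrak a_\varepsilon[u]^{(1-\nu)/2}\qquad(0<\nu\le\tfrac12). \tag{20}$$
To see this, scale to $\varepsilon=1$. If $\mathfrak a_1[u]\ge\|u\|_2^2$, use the second inequality. Otherwise use the first with $s=2/\nu$, together with $\|u\|_\infty\le C(\|u\|_s+\mathfrak a_1[u]^{1/2})$. The choice $\nu=1-2/r$ in (20) shows that $K<\infty$.

Put $A_\varepsilon=\mathfrak a_\varepsilon[u_\varepsilon]$ and $D_\varepsilon=b_\varepsilon\sum_{\mathcal V}|u_\varepsilon(\varepsilon v)|^r$. Then
$$D_\varepsilon\le\vartheta_\varepsilon A_\varepsilon,\qquad\|u_\varepsilon\|_p^p\le CA_\varepsilon^{(p-2)/2},\qquad\limsup\mathcal E_\varepsilon(u_\varepsilon)\le e_0(\mu)<0. \tag{21}$$
The first bound is the definition of $K$, rescaled. The last comes from testing with the normalized restriction of $S_\mu$ to the grid.

If $\vartheta_\varepsilon\le1-c$, then (21) and $p<4$ show that $A_\varepsilon$ is bounded.

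If $\vartheta_\varepsilon\ge1+c$, test with $\varepsilon^{-1}U(\cdot/\varepsilon)$, where $U$ has mass $\mu$ and nearly attains $K$. This gives $\mathcal E_\varepsilon(u_\varepsilon)\le-c'\vartheta_\varepsilon\varepsilon^{-2}$. On the other hand, $\mathcal E_\varepsilon(u_\varepsilon)\ge-C-\vartheta_\varepsilon A_\varepsilon$ by (21). So $A_\varepsilon\to\infty$.

It remains to identify the limit when $A_\varepsilon$ is bounded and when $A_\varepsilon\to\infty$.

*Suppose $A_\varepsilon$ is bounded.* By the previous paragraph $\limsup\vartheta_\varepsilon\le1$, so $b_\varepsilon\le C\varepsilon^{r-2}$. By (20) with small $\nu$, we get $D_\varepsilon\le C\varepsilon^{r-2-r\nu}\to0$. By (11) and (21), $\mathcal Au_\varepsilon$ is a minimizing sequence for $e_0(\mu)$, after multiplication by a factor tending to $1$. This gives the first alternative.

*Suppose $A_\varepsilon\to\infty$.* The Euler–Lagrange equation is
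$$\mathfrak a_\varepsilon(w,u_\varepsilon)+\Omega_\varepsilon\langle w,u_\varepsilon\rangle=\langle w,|u_\varepsilon|^{p-2}u_\varepsilon\rangle+\frac r2b_\varepsilon\sum_{v\in\mathcal V}\big(\bar w|u_\varepsilon|^{r-2}u_\varepsilon\big)(\varepsilon v).$$
Taking $w=u_\varepsilon$ and using $\mathcal E_\varepsilon(u_\varepsilon)<0$ gives
$$\mu\Omega_\varepsilon\ge\big(\tfrac12\min(p,r)-1\big)A_\varepsilon.$$
Now take $w=\chi^2u_\varepsilon$, where $0\le\chi\le1$ is Lipschitz and vanishes near $0$. Since $\operatorname{Re}\mathfrak a_\varepsilon(\chi^2u_\varepsilon,u_\varepsilon)\ge-C_\chi\mu$, we obtain
$$\Omega_\varepsilon\|\chi u_\varepsilon\|_2^2\le C_\chi\mu+CA_\varepsilon^{(p-2)/2}=o(A_\varepsilon).$$
So $\|\chi u_\varepsilon\|_2\to0$ for every such $\chi$. This is the second alternative.

### Part (b)

*Upper bounds.* Conditions (C2) and (C3) give $\limsup e_\varepsilon(\mu)\le e(\mu)$. Also $E(S_\mu)=e_0(\mu)$. If $S_\mu$ minimized $E$, its Euler–Lagrange equation and $f(0)=0$ would put it in the operator domain of $H$. An element of that domain with zero charges vanishes at the centres, whereas $S_\mu>0$. Hence $e(\mu)<e_0(\mu)$. In particular, every minimizer of $E$ has $Qu\ne0$.

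*Boundedness.* Suppose $u_\varepsilon$ has mass $\mu$ and $\|u_\varepsilon\|_\varepsilon\to\infty$. Then $u_\varepsilon/\|u_\varepsilon\|_\varepsilon\rightharpoonup0$, so (19) gives $\tau_ju_\varepsilon=o(\|u_\varepsilon\|_\varepsilon)$. Interpolating between the mass and (18) with a large exponent gives $\|u_\varepsilon\|_p^p=o(\|u_\varepsilon\|_\varepsilon^2)$, because $p<4$. The lower bound on $F_j$ then forces $E_\varepsilon(u_\varepsilon)\to+\infty$.

It follows that $e_\varepsilon(\mu)$ is bounded for small $\varepsilon$, and that the sequence in the theorem is bounded. Pass to a subsequence with $u_\varepsilon\rightharpoonup u$ and $u_\varepsilon\to u$ almost everywhere. Put $m=\|u\|_2^2$.

*Splitting.* Choose $v_\varepsilon\Rightarrow u$. By (19), the charges of $u_\varepsilon-v_\varepsilon$ tend to zero. So this difference is within $o(1)$, in $\|\cdot\|_\varepsilon$, of its component $\phi_\varepsilon$ in (15). On the grid $\mathfrak h_\varepsilon[\phi_\varepsilon]=\mathfrak a_\varepsilon[\phi_\varepsilon]$, and $\|\phi_\varepsilon\|_2^2\to\mu-m$. By (9), (19), the Brezis–Lieb lemma and (11),
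$$E_\varepsilon(u_\varepsilon)=E(u)+\mathfrak a_\varepsilon[\phi_\varepsilon]-\frac2p\|\phi_\varepsilon\|_p^p+o(1)\ge E(u)+e_0(\mu-m)+o(1). \tag{22}$$
Since $e(\mu)<e_0(\mu)$, this excludes $m=0$.

*No loss of mass.* Suppose $0<m<\mu$. Let $S=S_{\mu-m}$, and put $w_\varepsilon=(|v_\varepsilon|^2+S^2)^{1/2}$ on the grid. Then $|w_\varepsilon'|^2\le|v_\varepsilon'|^2+|S'|^2$, so
$$\mathfrak h_\varepsilon[w_\varepsilon]\le\mathfrak h_\varepsilon[v_\varepsilon]+\mathfrak a_\varepsilon[S].$$
Moreover $\|w_\varepsilon\|_2^2\to\mu$, $\tau_jw_\varepsilon\to|(Qu)_j|$, and
$$\|w_\varepsilon\|_p^p\to\int(|u|^2+S^2)^{p/2}>\|u\|_p^p+\|S\|_p^p.$$
Normalizing $w_\varepsilon$ gives $\limsup e_\varepsilon(\mu)<E(u)+e_0(\mu-m)$, which contradicts (22).

Thus $m=\mu$, and $u_\varepsilon\to u$ in $L^2$. By (C1) and (C3),
$$e(\mu)\le E(u)\le\liminf E_\varepsilon(u_\varepsilon)\le\limsup e_\varepsilon(\mu)\le e(\mu).$$
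So $u$ is a minimizer, the minimal energies converge, and $\|u_\varepsilon\|_\varepsilon\to\|u\|_X$. ∎
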